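\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\WFP}{\mathfrak{p}^{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\pr}{\mathsf{P}}
\newcommand{\qr}{\mathsf{Q}}
\newcommand{\up}{\underline{p}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

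\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The upper bound conjecture for classical groups]{The upper bound conjecture for wavefront sets of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70, 22E50; Secondary 22E35}
\keywords{Wavefront Sets, Local Arthur Packets, Nilpotent Orbits, Endoscopic Transfer, Bernstein Center}

\begin{abstract}
We prove the upper bound conjecture of Ciubotaru--Kim and Hazeltine--Liu--Lo--Shahidi for all irreducible admissible representations of symplectic, special orthogonal and unitary groups, quasi-split or not, over every $p$-adic field. For the quasi-split groups, we prove both parts of the Jiang conjecture on local Arthur packets. The main step determines the endoscopic transfer of geometric nilpotent orbits in every residual characteristic. It rests on the fact that the nilpotent orbital integrals of a classical group $G(V)$ are eigendistributions for the Bernstein center of $\GL(V)$. We also show that the generalized Shahidi conjecture on duals of $L$-packets holds for tempered and for special parameters, but fails in general.
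\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, where $p$ is any prime. Let $G$ be a \emph{classical group} over $F$, by which we mean the group of $F$-points of a pure inner form of one of the quasi-split groups $\RU_n$, $\SO_{2n+1}$, $\Sp_{2n}$, $\SO_{2n}^{\alpha}$. Near the identity, the character of an irreducible admissible representation $\pi$ of $G$ is a linear combination of Fourier transforms of nilpotent orbital integrals. We write $\WFP(\pi)$ for the set of maximal partitions among those of the orbits that occur. This is the (geometric) wavefront set of $\pi$.

An $L$-parameter $\phi$ determines a partition $\up(\phi)$ through its restriction to $\SL_2$, and a local Arthur parameter $\psi$ determines a partition $\up(\psi)$ through its restriction to the Arthur $\SL_2$. Let $d_{BV}$ be the Barbasch--Vogan duality, $\widehat{\pi}$ the Aubert--Zelevinsky dual of $\pi$, and $\phi_\pi$ the $L$-parameter of $\pi$. This paper is about the following two conjectures.

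\begin{conj}[Upper Bound Conjecture, \cite{HLLS24,CK25}]\label{conj UB}
For every irreducible admissible representation $\pi$ of $G$ and every $\lambda\in\WFP(\pi)$, we have $\lambda\leq d_{BV}(\up(\phi_{\widehat{\pi}}))$.
\end{conj}

\begin{conj}[Jiang Conjecture, \cite{Jia14,LS26}]\label{conj Jiang}
Let $\psi$ be a local Arthur parameter of $G$, with packet $\Pi_\psi$.
\begin{enumerate}
\item[(i)] If $\pi\in\Pi_\psi$ and $\lambda\in\WFP(\pi)$, then $\lambda\leq d_{BV}(\up(\psi))$.
\item[(ii)] If $G$ is quasi-split, then $\WFP(\pi)=\{d_{BV}(\up(\psi))\}$ for some $\pi\in\Pi_\psi$.
\end{enumerate}
\end{conj}

Hazeltine, Liu, Lo and Shahidi (\cite{HLLS24}) reduced Conjecture \ref{conj UB} to the representations whose duals are discrete series. Under a hypothesis on the closure ordering, they showed that it is equivalent to Conjecture \ref{conj Jiang}(i). Ciubotaru and Kim (\cite{CK25}) independently reduced it to the duals of tempered representations, and treated depth-zero supercuspidal representations. For $p$ large, families of unipotent representations were treated in \cite{Wal18,CMBO25}. Liu and Shahidi (\cite{LS26}) studied Conjecture \ref{conj Jiang} by means of endoscopic character identities.

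The strongest earlier result that we know is due to Atobe and Ciubotaru (\cite[Theorem 1.4]{AC26}). Their group is a split $\SO_{2n+1}$ with $p>6n+3$, or a split $\Sp_{2n}$ or $\SO_{2n}$ with $p>6n$. They show that $d_{BV}(\up(\psi))$ occurs in $\Pi_\psi$ and that all other orbits which occur have smaller \emph{dimension}. They obtain the two conjectures for these groups under a further hypothesis on the twisted transfer of nilpotent orbital integrals. A proof for duals of tempered representations, by Liu, Lo, Shahidi and Zhang, is announced in \cite{HLLS24} as being in preparation. We have not seen it.

Our first two results need no restriction on $p$, no splitness, and neither of the above hypotheses.

\begin{thm}\label{thm UB}
Conjecture \ref{conj UB} holds for every classical group over every $p$-adic field.
\end{thm}

\begin{thm}\label{thm Jiang}
Both parts of Conjecture \ref{conj Jiang} hold for every quasi-split classical group over every $p$-adic field. If $G$ is not quasi-split, Part (i) holds for every packet $\Pi_\psi$ that satisfies the endoscopic character identities.
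\end{thm}

As in the works above, the passage from characters of $G$ to twisted characters of general linear groups is made by endoscopy. The obstacle is to control nilpotent orbits under transfer. Waldspurger (\cite{Wal01}) did this for ordinary endoscopy of unramified groups with $p$ large. We give a different method, which works for all $p$ and also covers the twisted transfer that we need. To a partition $\lambda$ we attach a sequence of integers $\pr(\lambda)$, its \emph{profile} (Definition \ref{def profile}). It is given by a simple formula in the partial sums of $\lambda$, and it determines $\lambda$. Our third result is the following.

\begin{thm}\label{thm transfer}
Let $H_1\times H_2$ be an endoscopic group of $G$ as in \S\ref{sec factors}. For $i=1,2$, let $D_i$ be a stable linear combination of nilpotent orbital integrals on $\h_i$, all with the same partition $\lambda_i$. Then the transfer of $D_1\otimes D_2$ to $\g$ is a linear combination of nilpotent orbital integrals whose partition $\lambda$ satisfies
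\[\pr(\lambda)=\pr(\lambda_1)+\pr(\lambda_2).\]
\end{thm}

It is natural to ask whether the bound in Theorem \ref{thm UB} is attained in the dual $\widehat{\Pi}_\phi=\{\widehat{\sigma}\mid\sigma\in\Pi_\phi\}$ of every $L$-packet of a quasi-split group. This is Part (ii) of the generalized Shahidi conjecture on duals of $L$-packets, stated in \cite[Conjecture 1.12]{HLLS24}. Our last result shows that the answer is no.

\begin{thm}\label{thm L-packets}
\
\begin{enumerate}
\item[(a)] Let $G$ be quasi-split. Suppose that $\phi$ is tempered, or that $\up(\phi)$ is special, that is, fixed by $d_{BV}^2$. Then $\WFP(\pi)=\{d_{BV}(\up(\phi))\}$ for some $\pi\in\widehat{\Pi}_\phi$. In particular, this holds for all $\phi$ if $G$ is unitary.
\item[(b)] Let $m=|F^\times/F^{\times2}|$. The group $\Sp_{4m}(F)$ has an $L$-parameter $\phi$ such that $d_{BV}(\up(\phi))\notin\WFP(\pi)$ for all $\pi\in\widehat{\Pi}_\phi$.
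\end{enumerate}
\end{thm}

The proofs of Theorems \ref{thm UB}, \ref{thm Jiang} and \ref{thm transfer} have three steps.
\begin{enumerate}
\item[Step 1:] The Lie algebra of $G=G(V)$ is a space of forms, so $\GL(V)$ acts on it. We show that each nilpotent orbital integral is an eigendistribution for the Bernstein center of $\GL(V)$, and that the Godement--Jacquet $\gamma$-factor of its eigencharacter encodes the profile. The induction is the column removal of Kraft and Procesi (\cite{KP82}).
\item[Step 2:] We express the Godement--Jacquet operator through the Fourier transform and the inversion $X\mapsto X^{-1}$. Both commute with endoscopic transfer. Hence $\gamma$-factors multiply and profiles add.
\item[Step 3:] We bound the germs of twisted characters of $\GL_N$, and insert the bound in the character identities.
\end{enumerate}
Step 3 follows the strategy of Konno (\cite{Kon02}) and Varma (\cite{Var17}) for the generic packet conjecture, as carried over to Arthur packets in \cite{LS26,AC26}. The splitting of $\psi$ by parity, which we use for Conjecture \ref{conj Jiang}(ii), is also used in \cite{AC26}.

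\begin{remark}\label{rmk scope}
We use the endoscopic classification, which defines the objects in the conjectures; see \S\ref{sec identities}. For even special orthogonal groups it is known only up to the outer automorphism. So, as in \cite[\S7]{HLLS24}, we work with partitions and do not separate the two orbits of a very even partition. We prove nothing about exceptional groups or about inner forms that are not pure. By \cite[Theorem 1.8]{HLLS24}, Theorem \ref{thm UB} gives the corresponding upper bound for ABV-packets if these are preserved by the Aubert--Zelevinsky involution.
\end{remark}

The paper is organized as follows. In \S\ref{sec groups} we fix notation and study profiles. In \S\ref{sec endoscopy} we recall what we need from endoscopy. Steps 1, 2 and 3 are carried out in \S\ref{sec center}, \S\ref{sec compat} and \S\ref{sec twisted}. Theorems \ref{thm UB}, \ref{thm Jiang} and \ref{thm transfer} are proved in \S\ref{sec proofs}, and Theorem \ref{thm L-packets} in \S\ref{sec L-packets}.

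\section{Groups, wavefront sets and partitions}\label{sec groups}

\subsection{Groups}
Let $E$ be $F$ or a quadratic extension of $F$. We write $|\cdot|$, $v$, $\varpi$, $\mathfrak{o}$ and $q$ for the normalized absolute value, the valuation, a uniformizer, the ring of integers and the residue cardinality of $E$. If $E\neq F$, we fix $\delta\in E^\times$ of trace zero and let $\eta$ be the quadratic character of $F^\times$ attached to $E$. For a matrix $x$ over $E$, let $x^\dagger$ be its conjugate transpose and let $\tr x\in F$ be its trace followed by $\tr_{E/F}$. Fix a non-trivial character $\psi_F$ of $F$. We put $\GL_N=\GL_N(E)$ and $\CS(\cdot)=C_c^\infty(\cdot)$. The letter $C$ denotes non-zero constants.

For $\epsilon=\pm1$, let $\CH_N^\epsilon=\{x\in M_N(E)\mid x^\dagger=\epsilon x\}$. Put $e=\epsilon$ if $E=F$, and $e=0$ otherwise. The group $\GL_N$ acts on $\CH_N^{\pm\epsilon}$ by $g\cdot x=gxg^\dagger$, and this multiplies Lebesgue measure by $|\det g|^{N\pm e}$. It acts on functions by $(gf)(x)=f(g^{-1}\cdot x)$. A superscript $\times$ denotes the subset of invertible matrices.

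An element $h\in\CH_N^{\epsilon,\times}$ defines an $\epsilon$-Hermitian space $V$, with adjoint $g^*=h^{-1}g^\dagger h$. Let $\RU(V)$ be its isometry group, $G=G(V)$ the identity component, and $\g=\g(V)=\{X\mid X^*=-X\}$ the Lie algebra. The map $b\mapsto bh$ identifies $\CH_N^{-\epsilon}$ with $\g$. Thus $\GL_N$ acts on $\g$ by
\[g\cdot X=gXg^*,\]
extending the adjoint action of $\RU(V)$. We say that $V$ has type $A$, $B$, $C$ or $D$ and rank $n$ if it is, respectively, Hermitian of dimension $n$, orthogonal of dimension $2n+1$, symplectic of dimension $2n$, or orthogonal of dimension $2n$. Orbits in $\g$ are always $\RU(V)$-orbits. In type $D$, representations are taken up to $\RU(V)$-conjugacy, and characters and distributions are averaged over $\RU(V)/G$.

\subsection{Wavefront sets}
Put $\langle X,Y\rangle=\frac12\tr(XY)$ and $\CF f(X)=\int_\g f(Y)\psi_F(\langle X,Y\rangle)\,dY$. Let $D_V$ be the Weyl discriminant on $\g$. The invariant measure $\mu_\OO$ on a nilpotent orbit $\OO$ is a Radon measure on $\g$ (\cite{Rao72}). By \cite{HC99}, the distribution $\widehat{\mu}_\OO=\mu_\OO\circ\CF$ is a locally integrable function, locally constant on the regular semisimple set, and
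\[\xi_\OO:=|D_V|^{1/2}\,\widehat{\mu}_\OO\]
is locally bounded. The $\xi_\OO$ are linearly independent and homogeneous under $F^{\times2}$. For a virtual character $\Theta$ we have $\Theta(\exp X)=\sum_\OO c_\OO(\Theta)\widehat{\mu}_\OO(X)$ near $0$. We say that $\OO$ \emph{occurs} if $c_\OO(\Theta)\neq0$, and we put $\xi_\Theta=\sum_\OO c_\OO(\Theta)\xi_\OO$.

The following facts are in \cite{MW87}, completed for $p=2$ by \cite{Var14}.
\begin{enumerate}
\item[(W1)] If $\pi$ is irreducible and no orbit occurring in $\pi$ other than $\OO$ has $\OO$ in its closure, then $c_\OO(\pi)$ is a positive multiple of the dimension of the degenerate Whittaker model for $\OO$. Hence the maximal orbits of a representation of finite length are the maximal ones among the orbits of its constituents.
\item[(W2)] The orbits occurring in $\Ind_{MU}^G\sigma$ meet $\overline{\OO}+\mathfrak{u}$ for some $\OO$ occurring in $\sigma$. Their maximal partitions are the maximal ones among those induced from $\WFP(\sigma)$.
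\item[(W3)] Let $\pi_\psi$ be the representation of $\GL_N$ with Arthur parameter $\psi$, and let $\nu=\up(\psi)^*$ be the transpose of $\up(\psi)$. Near $1$, the character of $\pi_\psi$ is that of $\sum_{\lambda\leq\nu}c_\lambda\Ind_{P_\lambda}^{\GL_N}1$ with $c_\nu=1$. Here $P_\lambda$ has blocks of sizes $\lambda^*$. (See also \cite{How74,Zel80}.)
\end{enumerate}

\subsection{Profiles of partitions}
For a partition $\lambda$, padded with zeros, put $S_k(\lambda)=\lambda_1+\dots+\lambda_k$. Let $\up$ be the partition of a nilpotent orbit in the dual Lie algebra of a group of type $X$. Recall (\cite{BV85}, \cite[\S3]{Ach03}) that $d_{BV}(\up)$ is the largest partition of type $X$ below $\nu'$, where $\nu'$ is $\up^*$ in types $A$ and $D$, is $\up^*$ with its first part increased by $1$ in type $B$, and is $\up^*$ with its last part decreased by $1$ in type $C$.

\begin{defn}\label{def profile}
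In type $A$, put $\pr_k(\lambda)=S_k(\lambda)$ and $\qr_k(\up)=S_k(\up^*)$. In types $B$, $C$, $D$, put
\[\pr_k(\lambda)=\Big\lfloor\frac{S_k(\lambda)+\tau_k}{2}\Big\rfloor,\qquad \qr_k(\up)=\Big\lfloor\frac{S_k(\up^*)}{2}\Big\rfloor,\]
where $\tau_k=0$ for even $k$, and $\tau_k=-1,0,1$ for odd $k$ in types $B,C,D$ respectively. The sequence $\pr(\lambda)=(\pr_k(\lambda))_{k\geq0}$ is the \emph{profile} of $\lambda$. Sequences are added and compared term by term.
\end{defn}

Let $\lambda$ be of type $B$, $C$ or $D$. Call $k$ \emph{good} if $S_k(\lambda)+\tau_k$ is even. This means that the number of odd terms (type $C$), or of even terms (types $B,D$), among $\lambda_1,\dots,\lambda_k$ is even. Such terms come in equal pairs. Hence
\begin{equation}\label{eq good}
\text{if $k$ is not good, then $\lambda_k=\lambda_{k+1}$ and $k\pm1$ are good.}
\end{equation}
Also $S_k(\up^*)=|\up|-\sum_i\max(p_i-k,0)$, so that
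\begin{equation}\label{eq parity}
S_k(\up^*)\equiv|\up|\pmod 2
\end{equation}
if $\up$ is symplectic and $k$ is even, or if $\up$ is orthogonal and $k$ is odd.

\begin{lemma}\label{lem order}
Let $\lambda$ be a partition of type $X$ and let $\up$ be as above, of the same rank.
\begin{enumerate}
\item[(a)] For any partition $\nu$ with $|\nu|=|\lambda|$, we have $\lambda\leq\nu$ if and only if $\pr(\lambda)\leq\pr(\nu)$. In particular, a partition of type $X$ is determined by its profile.
\item[(b)] We have $\lambda\leq d_{BV}(\up)$ if and only if $\pr(\lambda)\leq\qr(\up)$. If $\pr(\lambda)=\qr(\up)$, then $\lambda=d_{BV}(\up)$.
\item[(c)] We have $\qr(\up_1)+\qr(\up_2)\leq\qr(\up_1\sqcup\up_2)$. Equality holds in type $A$, and whenever all multiplicities in one of the $\up_i$ are even.
\end{enumerate}
\end{lemma}
\begin{proof}
Type $A$ is clear. In (a), one implication is clear. Suppose that $\pr(\lambda)\leq\pr(\nu)$. For good $k$ we have $S_k(\lambda)+\tau_k=2\pr_k(\lambda)\leq S_k(\nu)+\tau_k$. For the other $k$, \eqref{eq good} gives
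\[2S_k(\lambda)=S_{k-1}(\lambda)+S_{k+1}(\lambda)\leq S_{k-1}(\nu)+S_{k+1}(\nu)\leq2S_k(\nu).\]

For (b), we claim that $\pr(\nu')=\qr(\up)$. In type $C$ this holds because $S_k(\nu')=\min(S_k(\up^*),2n)$. In types $B$ and $D$, the number $S_k(\nu')+\tau_k$ is $S_k(\up^*)$ or $S_k(\up^*)+1$, and in the second case $S_k(\up^*)$ is even by \eqref{eq parity}. The claim and (a) give the equivalence. If $\pr(\lambda)=\qr(\up)$, then $\pr(d_{BV}(\up))\leq\pr(\lambda)$, so also $d_{BV}(\up)\leq\lambda$.

Part (c) holds because $S_k(\up^*)=\sum_i\min(p_i,k)$ is additive under $\sqcup$.
\end{proof}

We now encode profiles by rational functions. Put $\Gamma(t)=(1-qt)/(1-t)$. For an eventually constant sequence of integers $\pr$ with $\pr_0=0$, put
\[\gamma_\pr(t)=\prod_{k\geq1}\Big(\frac{1-q^kt}{1-q^{k-r}t}\Big)^{\pr_k-\pr_{k-1}},\]
where $r=2$ if $E=F$, and $r=1$ otherwise. We write $\gamma\doteq\gamma'$ if $\gamma/\gamma'$ is a non-zero monomial in $t$. Then $\gamma_{\pr+\pr'}=\gamma_\pr\gamma_{\pr'}$. Moreover $\gamma_\pr\doteq\gamma_{\pr'}$ only if $\pr=\pr'$, as one sees from the largest $k$ at which the exponents differ.

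Write $[i,j]=\{i,i+1,\dots,j\}$. Unions below are unions of multisets, and $w+u$ is the translate of a multiset $w$ by a number $u$. If $\lambda$ has columns $c_1\geq c_2\geq\cdots$, define
\[a(\lambda)=\bigcup_{j\text{ odd}}[0,c_j-1]\ \cup\bigcup_{j\text{ even}}[e,c_j-1+e].\]
Let $w(\lambda)$ be $a(\lambda)$ in types $A$ and $C$, and $a(\lambda)-1$ in type $D$. In type $B$, let it be $a(\lambda)-1$ with one copy of $-1$ removed.

\begin{lemma}\label{lem gamma}
We have $\prod_{y\in w(\lambda)}\Gamma(q^yt)=\gamma_{\pr(\lambda)}(t)$.
\end{lemma}
\begin{proof}
For $k\geq0$, let $M_k$ be the number of $y\in w(\lambda)$ with $y<k$. In type $A$ we have $M_k=S_k(\lambda)$, and the lemma follows. In the other types, a column of length $c$ contributes $[0,c-1]$ or $[-1,c-2]$, hence $\min(c,k)$ or $\min(c,k+1)$ elements. The second case occurs for the even columns in type $C$, and for the odd columns in types $B$ and $D$. So $M_k-S_k(\lambda)$ is $\lceil\lambda_{k+1}/2\rceil-1$, $\lfloor\lambda_{k+1}/2\rfloor$, $\lceil\lambda_{k+1}/2\rceil$ in types $B,C,D$. In all three types,
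\[M_k=\big\lfloor\tfrac12\big(S_k(\lambda)+\tau_k+S_{k+1}(\lambda)+\tau_{k+1}\big)\big\rfloor=\pr_k(\lambda)+\pr_{k+1}(\lambda),\]
because one of $k,k+1$ is good. Thus $w(\lambda)$ is the union over $k\geq 1$ of $\pr_k(\lambda)-\pr_{k-1}(\lambda)$ copies of $\{k-2,k-1\}$.
\end{proof}

\section{Endoscopy and local Arthur packets}\label{sec endoscopy}

\subsection{Regular orbits}\label{sec regular}
Throughout, $W$ denotes a space of type $D$ if $E=F$, and of type $A$ otherwise. Let $\CX(W)$ be the set of orbits of elements of $\g(W)$ with distinct non-zero eigenvalues. Let $\CX_n$ be the disjoint union of the $\CX(W)$ over the isometry classes of rank $n$. We call the $\CX(W)$ its \emph{components}.

Let $V$ be of type $B$ or $C$ and rank $n$. Let $\CX(V)$ be the set of orbits of elements $X\in\g(V)$ with $2n$ distinct non-zero eigenvalues. In type $B$, let $W$ be the image of $X$. In type $C$, let $W$ be $V$ with the symmetric form $h(X\cdot,\cdot)$. In both cases $X\in\g(W)$, and
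\begin{equation}\label{eq disc}
|D_V(X)|=C\,|D_W(X)|\,|{\det}_WX|.
\end{equation}
This identifies $\CX(V)$ with a union of components of $\CX_n$. In type $C$ we get all of them, and every component arises from some $V$ of type $B$. We extend functions on $\CX(V)$ by zero to $\CX_n$.

For $X\in\CX_n$, let $R_X\in F[y]$ be the monic polynomial of degree $n$ whose roots are the $x^2$ (if $E=F$) or the $x/\delta$ (if $E\neq F$), where $x$ runs over the eigenvalues of $X$. A function on $\CX_n$ is \emph{stable} if it depends only on $R_X$. If $E=F$, the square class of $R_X(0)$ and the discriminant of $W$ determine each other. Every monic square-free $R$ with $R(0)\neq0$ is of the form $R_X$, with $X$ in any quasi-split $\g(W)$ of the right rank (and discriminant, if $E=F$).

Write $F[y]/R_X=\prod_iF_i$, and let $y_i$ be the image of $y$ in $F_i$. Then $W\cong\bigoplus_iK_i$, where $K_i$ is $F_i[x]/(x^2-y_i)$ or $F_i\otimes_FE$. The form is $\sum_i\tr_{K_i/E}(c_i\bar{u}_iv_i)$ for some $c_i\in F_i^\times$. Let $\sgn_i$ be the character of $F_i^\times$ attached to $K_i/F_i$.

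\subsection{Transfer factors}\label{sec factors}
For $G$ of type $A,B,C,D$, we consider the endoscopic groups $H_1\times H_2$ of types $(A,A)$, $(B,B)$, $(C,D)$, $(D,D)$ respectively, with ranks $n_1+n_2=n$. For $a\in F^\times$ and a monic factor $R_2$ of $R_X$, put
\[\Delta_a(R_2,X)=\prod_{i\,:\,R_2(y_i)=0}\sgn_i\big(a\,c_i\,R_X'(y_i)\big).\]
In this notation, the explicit formulas of Waldspurger (\cite[Chapter X]{Wal01}, \cite{Wal10}) read as follows. There is an $a$, depending on $V$, such that the transfer factor for $\g$, without $\Delta_{IV}$, is $C\Delta_a(R_2,X)$. Here $R_2$ is the polynomial of the component in $\h_2$. The transfer factor of the group is given by the same formula near $1$. If $G$ is quasi-split, we may choose $a$ so that $c_i=(aR_X'(y_i))^{-1}$ on a Kostant section. Then all the $\Delta_a(R_2,X)$ equal $1$ there, in accordance with \cite{Kot99}.

The quotient $\Delta_a/\Delta_1$ is the Hilbert symbol $(a,(-1)^{n_2}R_2(0))$ if $E=F$, and is $\eta(a)^{n_2}$ otherwise. The function $\Delta_a(R_X,X)$ is constant on each component, being a transfer factor between inner forms. For stable functions $\xi_i$ on $\CX_{n_i}$, define a function on $\CX_n$ by
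\[(\xi_1\star_a\xi_2)(X)=\sum_{\substack{R_X=R_1R_2\\ \deg R_i=n_i}}\Delta_a(R_2,X)\,\xi_1(R_1)\,\xi_2(R_2).\]

\subsection{Character identities}\label{sec identities}
We use the endoscopic classification of \cite{Art13,Mok15}, completed by \cite{AGIKMS,HD26}, and its extension to pure inner forms in \cite{KMSW14,MR18,Ish24,Pen25}.

Let $\psi$ be a local Arthur parameter of a quasi-split classical group of rank $n$, and let $N$ be its dimension. It defines a stable virtual character $S\Theta_\psi$. We put $\xi_\psi=\xi_{S\Theta_\psi}$, viewed as a stable function on $\CX_n$, and $\qr(\psi)=\qr(\up(\psi))$. In type $D$, the function $\xi_\psi$ is zero on polynomials with the wrong discriminant.

Let $V_0$ be any space of dimension $N$ that is of type $A$ if $E\neq F$, of type $C$ if $E=F$ and $N$ is even, and of type $B$ otherwise. Put $\theta(g)=(g^*)^{-1}$ on $\GL(V_0)$. Choose an isomorphism $A_\theta:\pi_\psi\to\pi_\psi\circ\theta$, and let $\widetilde{\Theta}_\psi$ be the twisted character $f\mapsto\operatorname{trace}(\pi_\psi(f)A_\theta)$. It is the twisted transfer of $S\Theta_\psi$. The norm of $\exp(X/2)\theta$ has the same non-trivial eigenvalues as $\exp X$. By \cite{Wal10}, the twisted transfer factor near $\theta$ is $C\Delta_a(R_X,X)$ if $\psi$ is a parameter of a group of type $D$, and is constant otherwise. So for each component $\CX(W)\subset\CX(V_0)$ there is $C_W\neq0$ such that
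\begin{equation}\label{eq twisted}
|D_{V_0}(X)|^{1/2}\,\widetilde{\Theta}_\psi(\exp(X/2))=C_W\,\xi_\psi(R_X)\qquad\text{for small }X\in\CX(W).
\end{equation}

Now let $\psi$ be a parameter of $G=G(V)$. An involution in its centralizer gives a decomposition $\psi=\psi_1\oplus\psi_2$. Up to twists by characters, $\psi_1$ and $\psi_2$ are parameters of the factors of an endoscopic group $H_1\times H_2$, and $\up(\psi)=\up(\psi_1)\sqcup\up(\psi_2)$. Let $\Theta(\psi_1,\psi_2)$ be the transfer of $S\Theta_{\psi_1}\otimes S\Theta_{\psi_2}$ to $G$. By \S\ref{sec factors},
\begin{equation}\label{eq ordinary}
\xi_{\Theta(\psi_1,\psi_2)}=C\,\xi_{\psi_1}\star_a\xi_{\psi_2}\qquad\text{on }\CX(V).
\end{equation}
This holds near $0$, hence everywhere by homogeneity. The endoscopic character identities for $\Pi_\psi$, together with Fourier inversion on the component group, give the following.
\begin{enumerate}
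\item[(E)] Each $\Theta(\psi_1,\psi_2)$ is a linear combination of characters of members of $\Pi_\psi$. Each member of $\Pi_\psi$ is a summand of a finite sum of members whose character is a linear combination of the $\Theta(\psi_1,\psi_2)$.
\end{enumerate}
Property (E) holds for all $\psi$ if $G$ is quasi-split, and for tempered $\psi$ in general. The Aubert--Zelevinsky involution commutes with ordinary and twisted transfer up to sign (\cite{Hir04}, \cite[Appendix A]{Xu17}). So if $\phi$ is tempered, then for every $G$ the set $\widehat{\Pi}_\phi$ satisfies (E) for the parameter $\psi(w,x,y)=\phi(w,y)$. For this parameter, $\up(\psi)=\up(\phi)$.

\section{Nilpotent orbital integrals and the Bernstein center}\label{sec center}

\subsection{The Godement--Jacquet operator}
Let $\CZ_N$ be the Bernstein center of $\GL_N$ (\cite{Ber84}). For a multiset $w$ of $N$ real numbers and $z\in\CZ_N$, let $z(w)$ be the value of $z$ on the cuspidal support $\{|\cdot|^{y+(N+1)/2}\}_{y\in w}$. The trivial representation corresponds to $w=[-N,-1]$. A linear form $\ell$ on a smooth representation has \emph{infinitesimal character} $w$ if $\ell\circ z=z(w)\ell$ for all $z\in\CZ_N$.

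Let $K=1+\varpi^lM_N(\mathfrak{o})$ with $l\geq1$, and let $\Lambda$ run over the lattices $\varpi^{-m}M_N(\mathfrak{o})$. The integral $\int_K\psi_F(\tr kg)\,dk$ vanishes for $g$ outside one such lattice $\Lambda_K$. Hence, for a left $K$-invariant locally integrable function $U$ on $M_N(E)$,
\begin{equation}\label{eq stabilize}
\int_\Lambda\psi_F(\tr g)\,U(g)\,dg\quad\text{does not depend on }\Lambda\supset\Lambda_K,
\end{equation}
where $dg$ is additive Haar measure. For a vector $u$ in a smooth representation and $\Lambda$ large, put
\[T_ku=\int_{g\in\Lambda,\ v(\det g)=k}\psi_F(\tr g)\,g^{-1}u\,dg,\qquad T(t)u=\sum_kt^k\,T_ku.\]
Then $T_k\in\CZ_N$, and $T_ku=0$ for $k\ll0$. Apply the functional equation of \cite{GJ72} to the characteristic function of $K$. It shows that $T(t)$ acts on an irreducible representation by its $\gamma$-factor, expanded as a Laurent series. In particular $T(t)$ is multiplicative under parabolic induction, and
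\begin{equation}\label{eq GJ}
T(t)(w)\doteq\prod_{y\in w}\Gamma(q^yt).
\end{equation}
We say that $\ell$ has \emph{eigenvalue} $\gamma(t)$ if $\ell\circ T(t)=\gamma(t)\ell$.

We need four rules for distributions on spaces of forms.
\begin{enumerate}
\item[(R1)] On invertible forms, multiplying a distribution by $|\det|^s$ changes an infinitesimal character $w$ to $w+2s$, and an eigenvalue $\gamma(t)$ to $\gamma(q^{2s}t)$.
\item[(R2)] If a distribution $D$ on $\g$ has infinitesimal character $w$, then $D\circ\CF$ has infinitesimal character $-1-e-w$. Indeed, $\CF(gf)=|\det g|^{N-e}(g^*)^{-1}\CF f$.
\item[(R3)] Let $\GL_N$ act on pairs in $\CH_N^\epsilon\times\CH_N^{-\epsilon}$ by $(h,b)\mapsto((g^\dagger)^{-1}\cdot h,\,g\cdot b)$. An invariant distribution $\Phi$ on an invariant open product set satisfies $\Phi(g^\dagger f_1\otimes f_2)=\Phi(f_1\otimes gf_2)$. The anti-involution $g\mapsto g^\dagger$ acts on $\CZ_N$ without changing the values $z(w)$. So $\Phi$ has infinitesimal character $w$ in one variable if and only if it does in the other.

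A $\RU(V)$-invariant distribution $D$ on $\g(V)$ or $\g(V)^\times$ defines such a $\Phi$, by integration over $\GL_N/\RU(V)$, with $h$ running over the orbit of the form of $V$. Then $D$ has infinitesimal character $w$ if and only if $\Phi$ does.
\item[(R4)] Let $N=N'+c$, and let $P$ be the stabilizer of $E^{N'}\subset E^N$. For a function $f$ on the forms of rank $N'$ in $\CH_N^{-\epsilon}$, put $\rho(f)(b')=f(\diag(b',0))$. This identifies the space of such test functions with the unnormalized induction of $\CS(\CH_{N'}^{-\epsilon,\times})\otimes1$ from $P$. So for each $z\in\CZ_N$ there is $z'\in\CZ_{N'}$ with
\[\rho(zf)=z'\rho(f),\qquad z'(w)=z\big((w-c)\cup[-c,-1]\big).\]
By multiplicativity, $\rho(T(t)f)=\gamma(t)\,T(q^{-c}t)\rho(f)$ for a fixed series $\gamma(t)\doteq\prod_{y=-c}^{-1}\Gamma(q^yt)$.
\end{enumerate}

\subsection{The infinitesimal character of a nilpotent orbit}

\begin{thm}\label{thm eigen}
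Let $V$ be an $\epsilon$-Hermitian space and $\OO\subset\g(V)$ a nilpotent orbit with partition $\lambda$. Then $\mu_\OO$ has infinitesimal character $-1-a(\lambda)$, and $\widehat{\mu}_\OO$ has infinitesimal character $a(\lambda)-e$.
\end{thm}
\begin{proof}
The second assertion follows from the first by (R2). We prove the first by induction on $N=\dim V$, for both signs $\epsilon$. The case $N=0$ is trivial.

Under (R3), $\mu_\OO$ corresponds to the invariant measure $m_\Omega$ on an orbit $\Omega$ of pairs $(h,b)$. Here $h$ lies in the orbit $\mathcal{A}$ of the form of $V$, and $bh$ is nilpotent of type $\lambda$. Let $c=c_1$ be the first column of $\lambda$, so that $b$ has rank $N'=N-c$. The pairs in $\Omega$ with $b=\diag(b',0)$ form one $P$-orbit $\Omega_P$. Let $h'$ be the upper left $N'\times N'$ block of $h$. Then $b'h'$ is the restriction of $bh$ to its image. Its type $\lambda'$ is $\lambda$ with the first column removed. The pairs $(h',b')$ so obtained form one $\GL_{N'}$-orbit $\Omega'$, and $b'$ is invertible. After exchanging the two variables, $\Omega'$ is an orbit of the same kind as $\Omega$, with sign $-\epsilon$. By induction and (R3), its invariant measure $m_{\Omega'}$ is a Radon measure on $\CH^\epsilon_{N'}\times\CH^{-\epsilon,\times}_{N'}$ with infinitesimal character $w'=-1-a(\lambda')$ in each variable. Here $a(\lambda')$ is formed with $-e$.

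By Witt's theorem, the fiber of $\Omega_P\to\Omega'$ over $(h',b')$ consists of all $h\in\mathcal{A}$ with upper left block $h'$. It is open in the affine space of the remaining entries of $h$. Let $dh''$ be Lebesgue measure on that space, and put
\[m_P=|\det h|^{-(c+e)/2}\,|\det b'|^{(c-e)/2}\,dh''\,dm_{\Omega'}.\]
Take an element of $P$ whose diagonal blocks have determinants $x_1,x_2$. It multiplies the first three factors by
\[|x_1x_2|^{c+e},\qquad|x_1|^{c-e},\qquad|x_1|^{-c}|x_2|^{-N-e}.\]
The product $|x_1|^c|x_2|^{-N'}$ is the modulus character of $P$. Therefore $m_\Omega$ is, up to a constant, the average of $m_P$ over $\GL_N(\mathfrak{o})$.

Let $f_1\in\CS(\mathcal{A})$, and let $f_2$ be a test function on the forms of rank $N'$. We obtain
\[m_\Omega(f_1\otimes f_2)=C\int_{\GL_N(\mathfrak{o})}m_{\Omega'}\Big((kf_1)^\flat\otimes|\det|^{(c-e)/2}\rho(kf_2)\Big)\,dk,\]
where $f^\flat(h')=\int f(h)|\det h|^{-(c+e)/2}dh''$ lies in $\CS(\CH_{N'}^\epsilon)$. By (R1) and (R4), this linear form in $f_2$ has infinitesimal character
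\[w=(w'-e)\cup[-c,-1]=-1-\big((a(\lambda')+e)\cup[0,c-1]\big)=-1-a(\lambda).\]

Finally, let $f_2\in\CS(\CH_N^{-\epsilon})$ be arbitrary and fixed by $K$. Cut it off by an increasing sequence of compact open $K$-stable subsets that exhaust the forms of rank $N'$. On $K$-invariant functions, a given $z\in\CZ_N$ acts by convolution with one compactly supported function. Since $m_\Omega$ is a Radon measure, dominated convergence gives $m_\Omega(f_1\otimes zf_2)=z(w)\,m_\Omega(f_1\otimes f_2)$.
\end{proof}

\subsection{Profiles of functions}
Call a function $\xi$ on $\CX(W)$ \emph{tame} if it is locally constant, and bounded when $R_X$ stays in a bounded set. It then defines the distribution $\xi|D_W|^{-1/2}dX$ on $\g(W)^\times$. An eigenvalue of this distribution is called an eigenvalue of $\xi$.

\begin{defn}
Let $\CE_\pr$ be the space of functions on $\CX_n$ whose restriction to each component is a finite sum of tame functions with eigenvalues $\doteq\gamma_\pr$.
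\end{defn}

The sum of the spaces $\CE_\pr$ is direct, because eigenvectors with distinct eigenvalues are linearly independent.

\begin{prop}\label{prop profile}
If $\OO\subset\g(V)$ has partition $\lambda$, then $\xi_\OO\in\CE_{\pr(\lambda)}$.
\end{prop}
\begin{proof}
By Lemma \ref{lem gamma}, we must show that on each component of $\CX(V)$ the function $\xi_\OO$ has an eigenvalue $\doteq\prod_{y\in w(\lambda)}\Gamma(q^yt)$. In types $A$ and $D$, this is Theorem \ref{thm eigen} together with \eqref{eq GJ}. In the other types, consider the distribution
\[D'=\xi_\OO\,|D_W|^{-1/2}\,|\det X|^{1/2}\,dX\qquad\text{on }\g(W)^\times.\]

In type $C$, use (R3) to pass from $\widehat{\mu}_\OO$ to a distribution on pairs of invertible forms, and then fix the symmetric form in place of the alternating one. The invariant measures on the two spaces of forms are $|\det b|^{-(N+1)/2}db$ and $|\det h|^{-(N-1)/2}dh$. So the exchange multiplies the density by $|\det X|$, and by \eqref{eq disc} the result is a multiple of $D'$. Thus $D'$ has infinitesimal character $a(\lambda)+1$. By (R1), removing $|\det X|^{1/2}$ gives $a(\lambda)=w(\lambda)$.

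In type $B$, the elements of $\g(V)$ whose image is a non-degenerate hyperplane isometric to $W$ form an open set. It fibers over $\RU(V)/(\RU(W)\times\{\pm1\})$ with fiber $\g(W)^\times$, and the Jacobian is $|\det_WX|$. By \eqref{eq disc}, the restriction of $\widehat{\mu}_\OO$ to this set is a multiple of $f\mapsto\int D'(\rho(gf))\,dg$. This construction is injective on invariant distributions on the fiber. By (R4) with $c=1$, the operator $T(t)$ acts fiber by fiber. Since $\widehat{\mu}_\OO$ has infinitesimal character $a(\lambda)-1$, it follows that $D'$ has an eigenvalue $\gamma$ with
\[\Gamma(q^{-1}t)\,\gamma(q^{-1}t)\doteq\prod_{y\in a(\lambda)}\Gamma(q^{y-1}t).\]
By (R1), $\gamma(q^{-1}t)$ is an eigenvalue of $\xi_\OO$, and it has the required form.
\end{proof}

\section{Compatibility with endoscopic transfer}\label{sec compat}

\subsection{Factorization of the Godement--Jacquet operator}
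Let $\g=\g(W)$ and $N=\dim W$, so that $e=1$ if $E=F$ and $e=0$ otherwise. Let $\one_j$ be the characteristic function of $\{X\in\g\mid v(\det X)=j\}$. Put $\omega(X)=\eta(\det(X/\delta))^N$ if $E\neq F$, and $\omega=1$ otherwise. Define
\[(If)(X)=\omega(X)\,|\det X|^{-(N-1-e)/2}f(X^{-1}),\]
and let $\alpha$ and $\beta$ be multiplication by $|\det X|^{-(1+e)/2}$ and $|\det X|^{-(1-e)/2}$. These last two exponents do not depend on $N$. The operator $T_k$ lowers $v(\det X)$ by $2k$. So for $f\in\CS(\g^\times)$ the sum $\CT f=\sum_kT_kf$ is a well-defined function on $\g^\times$.

\begin{lemma}\label{lem factor}
There is $C\neq0$ such that, for all $f\in\CS(\g^\times)$ and all $i$,
\[\one_i\CT f=C\sum_j\one_i\,\alpha I\CF\big(\one_j\,\beta I\CF f\big).\]
For each $i$ the sum is finite, and its terms vanish when $i$ or $j$ exceeds a bound depending only on $f$.
\end{lemma}
\begin{proof}
Let $K$ fix $f$. Then $\CT f(X)=\int_\Lambda\psi_F(\tr g)f(g\cdot X)\,dg$ for any $\Lambda\supset\Lambda_K$. By \eqref{eq stabilize}, this formula defines $\CT$ on all $K$-invariant functions in $\CS(\g)$. Put $u_j=\one_{-j}\CF f\in\CS(\g^\times)$. The series $\sum_ju_j$ converges to $\CF f$ in $L^1$. So $f=\sum_j\CF^{-1}u_j$ uniformly, with $K$-invariant terms, and $\CT f=\sum_j\CT\CF^{-1}u_j$ pointwise.

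For $X,Y\in\g^\times$, consider the quadratic form $\mathfrak{q}(g)=\langle g\cdot X,Y\rangle$ on $M_N(E)$. Its polar form is $\tr(g_1Xg_2^*Y)$, so
\[\tr g-\mathfrak{q}(g)=-\mathfrak{q}(g-Y^{-1}X^{-1})+\langle X^{-1},Y^{-1}\rangle.\]
If $E=F$, then $\mathfrak{q}$ is a tensor product of two alternating forms, hence hyperbolic. If $E\neq F$, it is the trace of a tensor product of two Hermitian forms of dimension $N$. In both cases the Weil index of $-\mathfrak{q}$ is $C\omega(X)\omega(Y)$. Weil's formula (\cite{Wei64}) gives
\[\int_\Lambda\psi_F(\tr g-\mathfrak{q}(g))\,dg=C\,\omega(X)\omega(Y)\,|\det XY|^{-N/2}\,\psi_F(\langle X^{-1},Y^{-1}\rangle)\]
for large $\Lambda$, uniformly for $Y$ in a compact subset of $\g^\times$. Integrate against $u_j(Y)$ and substitute $Y\mapsto Y^{-1}$, whose Jacobian is $|\det Y|^{-(N-e)}$. The result is
\[\CT\CF^{-1}u_j=C\,\alpha I\CF u_j',\qquad u_j':=\one_j\,\beta I\CF f.\]

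It remains to prove the finiteness. The $u_j'$ are $K$-invariant and supported in $\{Y\mid Y^{-1}\in L\}$, for a lattice $L$ independent of $j$. In particular they vanish for $j\gg0$. Let $Y^{-1}\in L$, and let $Z\in\g$ lie in a small lattice $L'$ depending only on $K$ and $L$. Then
\begin{equation}\label{eq root}
k=(1+ZY^{-1})^{1/2}\in K\qquad\text{and}\qquad k\cdot Y=Y+Z.
\end{equation}
So the $u'_j$ are invariant under translation by $L'$, and the $\CF u_j'$ are supported in one lattice. This gives the vanishing for $i\gg0$. It also shows that, for fixed $i$, only the values of $\CF u_j'$ on one compact subset of $\g^\times$ matter. For $X$ in this subset, \eqref{eq root} applied to $K^*$ shows that $K^*\cdot X$ is a union of cosets of a fixed lattice. Hence the average of $\psi_F(\langle k\cdot X,Y\rangle)$ over $k\in K^*$ vanishes for $Y$ outside a fixed lattice $L''$. Since $\CF u'_j$ is $K^*$-invariant and $u_j'$ vanishes on $L''$ for $j\ll0$, we get $\CF u_j'(X)=0$ for $j\ll0$.
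\end{proof}

\subsection{Transfer}
Let $\h=\g(W_1)\times\g(W_2)$ be the Lie algebra of an endoscopic group of $G(W)$. We say that $f\in\CS(\g)$ \emph{matches} $f'\in\CS(\h)$ if the normalized stable orbital integrals of $f'$ are the $\Delta_1$-weighted sums of the normalized orbital integrals of $f$. We use the following theorem of Waldspurger and Ng\^o (\cite{Wal97,Wal06,Ngo10}), which holds for every endoscopic datum over every $p$-adic field: each $f$ matches some $f'$, and then $\CF f$ matches $C\CF f'$, with $C$ independent of $f$ and $f'$.

Multiplication by a function of $|\det|$ preserves matching. So each $f\in\CS(\g^\times)$ matches an element of $\CS(\h^\times)=\CS(\g(W_1)^\times)\otimes\CS(\g(W_2)^\times)$.

\begin{prop}\label{prop T transfer}
There is $C\neq0$ such that, if $f\in\CS(\g^\times)$ matches $f'\in\CS(\h^\times)$, then $T_kf$ matches $C\sum_{k_1+k_2=k}(T_{k_1}\otimes T_{k_2})f'$ for all $k$.
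\end{prop}
\begin{proof}
We first show that $If$ matches $C(I\otimes I)f'$. We have
\[|D_W(X)|^{1/2}=|\det X|^{(N-1-e)/2}\,|D_W(X^{-1})|^{1/2}.\]
So the normalized orbital integral of $If$ at $X$ is $\omega(X)$ times that of $f$ at $X^{-1}$. Inversion preserves the correspondence of stable classes and does not change the $c_i$. Up to a constant and a square, it multiplies $R_X'(y_i)$ by $y_i^nR_X(0)$.

If $E=F$, then $\sgn_i(y_i)=\sgn_i(-1)$, and the square classes of $R_X(0)$ and $R_2(0)$ are fixed. So inversion multiplies $\Delta_1$ by a constant. If $E\neq F$, it multiplies $\Delta_1$ by
\[C\,\eta(R_2(0))^n\,\eta(R_X(0))^{n_2}=C\,\eta(R_1(0))^{n_2}\,\eta(R_2(0))^{n_1}.\]
The product of this with $\omega(X)$ is $C\eta(R_1(0))^{n_1}\eta(R_2(0))^{n_2}$, a constant multiple of the function $\omega\otimes\omega$ on $\h^\times$. This proves the claim.

On $\h$, let $\alpha$, $\beta$, $I$, $\CF$ denote the tensor products of the operators on the two factors, and define $\one_j$ by the total determinant. Then $\one_i\alpha I\CF(\one_j\beta I\CF f)$ matches a fixed multiple of the same expression in $f'$. Sum over $j$, and apply Lemma \ref{lem factor} to $\g$ and to each factor of $\h$. By the last assertion of that lemma, all sums involved are finite. We find that $\one_i\CT f$ matches $C\one_i(\CT\otimes\CT)f'$. We may assume that $v(\det)$ takes a single value $m$ on the supports of $f$ and $f'$. The case $i=m-2k$ is then the proposition.
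\end{proof}

\begin{thm}\label{thm star}
\
\begin{enumerate}
\item[(a)] If a finite sum $\sum_\pr\xi_\pr$ with $\xi_\pr\in\CE_\pr$ is stable, then each $\xi_\pr$ is stable.
\item[(b)] If $\xi_1\in\CE_{\pr}$ and $\xi_2\in\CE_{\pr'}$ are stable, then $\xi_1\star_a\xi_2\in\CE_{\pr+\pr'}$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\g(W)$ be quasi-split. Proposition \ref{prop T transfer}, with $\h=\g$ and $f'=0$, shows that the $T_k$ preserve the space of test functions whose stable orbital integrals vanish. Suppose that a stable function on $\CX(W)$ is a finite sum of tame functions with distinct eigenvalues. As a distribution, each summand is obtained from the sum by a polynomial in the $T_k$. So each summand is stable.

We prove (b), using the hypothesis only on one quasi-split component of each discriminant. By the previous paragraph and bilinearity, we may assume that $\xi_i$ is supported on the polynomials of one quasi-split $\g(W_i)$, and has an eigenvalue $\gamma_i$ there. Then $\Delta_a/\Delta_1$ is constant. On a component $\CX(W)$, the function $\xi_1\star_a\xi_2$ is zero unless $\g(W_1)\times\g(W_2)$ is endoscopic for $\g(W)$. In that case the Weyl integration formula gives
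\[(\xi_1\star_a\xi_2)(f)=C\,(\xi_1\otimes\xi_2)(f')\]
for matching $f$ and $f'$. By Proposition \ref{prop T transfer}, $\xi_1\star_a\xi_2$ has eigenvalue $C\gamma_1\gamma_2\doteq\gamma_{\pr+\pr'}$.

For (a), restrict $\xi_\pr$ to the chosen quasi-split components. It is stable there, so it extends to a stable function $\xi'_\pr$ on $\CX_n$. The proof of (b) with $n_2=0$ shows that $\xi_\pr'\in\CE_\pr$. Since $\sum\xi'_\pr=\sum\xi_\pr$, we get $\xi_\pr=\xi_\pr'$.
\end{proof}

\begin{lemma}\label{lem domain}
Let $\xi_1,\xi_2$ be non-zero tame stable functions on $\CX_{n_1},\CX_{n_2}$. Then the function $\xi_{12}(R)=\sum_{R=R_1R_2}\xi_1(R_1)\xi_2(R_2)$ on square-free polynomials is non-zero.
\end{lemma}
\begin{proof}
Let $\mathcal{P}$ be the set of monic irreducible polynomials other than $y$. It is a disjoint union of open subsets of the spaces $F^d$, and we give it Lebesgue measure. For a tame stable function $\xi$, extended by zero to polynomials of other degrees, and for $u\in\CS(\mathcal{P})$, put
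\[\widetilde{\xi}(u)=\sum_r\frac1{r!}\int_{\mathcal{P}^r}\xi(f_1\cdots f_r)\,u(f_1)\cdots u(f_r)\,df_1\cdots df_r.\]
This is a polynomial function of $u$. By polarization and local constancy, it is non-zero if $\xi\neq0$. Since $\widetilde{\xi}_{12}=\widetilde{\xi}_1\widetilde{\xi}_2$, the lemma follows.
\end{proof}

\section{Twisted characters of general linear groups}\label{sec twisted}

Keep the notation $\psi,N,V_0,\theta$ of \S\ref{sec identities}. Put $\nu=\up(\psi)^*$ and $\g=\g(V_0)$. Then $M_N(E)=\g\oplus\mathfrak{s}$, where $\mathfrak{s}$ is the space of self-adjoint matrices, and the sum is orthogonal for $\langle\,,\rangle$. By \cite{Clo87}, $\widetilde{\Theta}_\psi$ is locally integrable, and there is a linear combination $D$ of nilpotent orbital integrals on $\g$ such that
\begin{equation}\label{eq Clozel}
\widetilde{\Theta}_\psi(\exp Z\exp X\exp Z)=\widetilde{\Theta}_\psi(\exp X)=\widehat{D}(X)
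\end{equation}
for small $Z\in\mathfrak{s}$ and small regular $X\in\g$. The pair $(Z,X)$ gives coordinates near $1$, with linear part $2Z+X$.

The next lemma is a case of the twisted M{\oe}glin--Waldspurger theory of \cite{Kon02,Var17}; compare \cite[\S2.1]{AC26}. We include a proof, which works for all $p$ and for $E\neq F$.

\begin{lemma}\label{lem twisted}
\
\begin{enumerate}
\item[(a)] Every orbit occurring in $D$ has partition $\leq\nu$.
\item[(b)] Suppose that all parts of $\up(\psi)$ have the same parity. Then, for a suitable $V_0$, an orbit with partition $\nu$ occurs in $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) It suffices to treat an orbit $\OO$ that is maximal among those occurring in $D$. Fix $Y\in\OO$, a uniformizer $\varpi_F$ of $F$, and an $F$-lattice $L=L_\g\oplus L_{\mathfrak{s}}$. For large $m$, the set $K_m=\exp(\varpi_F^{3m}L)$ is a group, and $\chi_m(\exp U)=\psi_F(\langle\varpi_F^{-4m}Y,U\rangle)$ is a character of it. Let $f_m$ be $\chi_m^{-1}$ on $K_m$ and zero elsewhere. In our coordinates, $K_m$ is $\frac12\varpi_F^{3m}L_{\mathfrak{s}}\times\varpi_F^{3m}L_\g$, and $\chi_m$ depends only on $X$. By \eqref{eq Clozel}, $\widetilde{\Theta}_\psi(f_m)$ is a non-zero multiple of
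\[D\big(\varpi_F^{-4m}(Y+\varpi_F^mL_\g^\perp)\big),\]
where $L_\g^\perp\subset\g$ is the dual lattice. For large $m$, this set meets $\OO$ and no other orbit of $D$. So $\widetilde{\Theta}_\psi(f_m)\neq0$, and hence $\pi_\psi(f_m)\neq0$. This operator is a multiple of a projector, so its trace is non-zero. By the ordinary character expansion and (W3), the set $Y+\varpi_F^mL^\perp$ contains a nilpotent matrix of type $\leq\nu$. Letting $m\to\infty$, we see that $Y$ has type $\leq\nu$.

(b) We first choose $V_0$, with Gram matrix in $\GL_N(\mathfrak{o})$, and a matrix $Y_0$ that is $\GL_N(\mathfrak{o})$-conjugate to the Jordan matrix of type $\nu$. Suppose that $E=F$. If the parts of $\up(\psi)$ are even, the parts of $\nu$ come in equal pairs. If they are odd, the same holds after removing $\nu_1$, and $\nu_1\equiv N\pmod2$. Put each pair of Jordan blocks in duality, and on a remaining block of size $l$ use the form $(-1)^i\delta_{i+j,l+1}$. Then $Y:=Y_0$ lies in $\g$. If $E\neq F$, use the form $\delta_{i+j,l+1}$ on each block and put $Y=\delta Y_0\in\g$.

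Write $M=M_N(\mathfrak{o})$ and now let $K_m=1+\varpi^mM$. Choose $Y_m=a_mY_0\in F^\times Y$ such that the character $x\mapsto\psi_F(\frac12\tr_{E/F}(a_mx))$ of $E$ has conductor $\varpi^{2m}\mathfrak{o}$. This is possible. Indeed, if $E/F$ is ramified, such a character is trivial on $F$, and it has even conductor because $E$ and $F$ have the same residue field. Then $\chi_m(1+U)=\psi_F(\langle Y_m,U\rangle)$ is a $\theta$-invariant character of $K_m$. Define $f_m$ as before.

The multiplicity of $\chi_m$ in $\Ind_{P_\lambda}^{\GL_N}1$ is the number of flags $(\mathcal{V}_i)$ of free summands of $(\mathfrak{o}/\varpi^m)^N$, with steps of ranks $\lambda^*$, such that $Y_0\mathcal{V}_i\subset\mathcal{V}_{i-1}$. For $\lambda<\nu$ there is no such flag. For $\lambda=\nu$ the only one is $\mathcal{V}_i=\ker Y_0^i$. By (W3), the $\chi_m$-eigenspace of $\pi_\psi$ is a line when $m$ is large. The invertible operator $A_\theta$ preserves this line, so $\widetilde{\Theta}_\psi(f_m)\neq0$.

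Below, $l_1,l_2,l_3$ are constants independent of $m$. On the support of $f_m$ we have $X,Z\in\varpi^{m-l_1}M$. For such $X,Z$ and for $X'\in\g\cap\varpi^{m+l_2}M$, replacing $X$ by $X+X'$ changes $\exp Z\exp X\exp Z$ by $X'$ modulo $\varpi^{2m}M$. So it multiplies $f_m$ by $\psi_F(-\langle Y_m,X'\rangle)$. Hence the Fourier transform of $f_m$ in the variable $X$ is supported in $Y_m+\varpi^{-m-l_3}M$. By \eqref{eq Clozel}, the support of $D$ meets this set. Dividing by the scalar $Y_m/Y$ and letting $m\to\infty$, we find that an orbit of $D$ has partition $\geq\nu$. Now apply (a).
\end{proof}

\begin{prop}\label{prop stable}
We have $\xi_\psi=\sum_{\pr\leq\qr(\psi)}\xi_{\psi,\pr}$, a finite sum of stable functions $\xi_{\psi,\pr}\in\CE_\pr$. If all parts of $\up(\psi)$ have the same parity, then $\xi_{\psi,\qr(\psi)}\neq0$.
\end{prop}
\begin{proof}
Each component of $\CX_n$ lies in some $\CX(V_0)$. By \eqref{eq twisted} and Lemma \ref{lem twisted}(a), the restriction of $\xi_\psi$ to it is a linear combination of the $\xi_\OO$ with $\OO\subset\g(V_0)$ of partition $\lambda\leq\nu$. The space $V_0$ has type $A$, $B$ or $C$, and in these types
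\[\pr(\lambda)\leq\pr(\nu)=\qr(\psi),\]
where in type $B$ the equality follows from \eqref{eq parity}. Proposition \ref{prop profile} and Theorem \ref{thm star}(a) give the first assertion. By Lemma \ref{lem order}(a), the terms of profile $\qr(\psi)$ are exactly those with $\lambda=\nu$. So the second assertion follows from Lemma \ref{lem twisted}(b) and the linear independence of the $\xi_\OO$.
\end{proof}

\section{Proofs of the main results}\label{sec proofs}

By Proposition \ref{prop profile}, the component of $\sum c_\OO\xi_\OO$ in $\CE_\pr$ is the sum over the orbits $\OO$ of profile $\pr$. It vanishes only if all of their coefficients do.

\subsection{Proof of Theorem \ref{thm transfer}}
The transfer of $D_1\otimes D_2$ is supported on the nilpotent cone, so it is a linear combination $\sum c_\OO\mu_\OO$. Let $\xi_i$ be the normalized Fourier transform of $D_i$. It is stable and lies in $\CE_{\pr(\lambda_i)}$. Transfer commutes with the Fourier transform, so $\sum c_\OO\xi_\OO=C\,\xi_1\star_a\xi_2$ on $\CX(V)$. Now apply Theorem \ref{thm star}(b). \qed

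\subsection{Proof of Theorem \ref{thm Jiang}}\label{sec proof Jiang}
For Part (i) we use only (E). By \eqref{eq ordinary}, Proposition \ref{prop stable} and Theorem \ref{thm star}(b), an orbit occurring in $\Theta(\psi_1,\psi_2)$ has a partition $\lambda$ with
\[\pr(\lambda)\leq\qr(\psi_1)+\qr(\psi_2)\leq\qr(\psi).\]
The last inequality is Lemma \ref{lem order}(c). By Lemma \ref{lem order}(b), $\lambda\leq d_{BV}(\up(\psi))$. By (E), each $\pi\in\Pi_\psi$ is a summand of a representation all of whose orbits satisfy this bound. By (W1), so do the orbits of $\pi$.

For Part (ii), let $\psi_1$ and $\psi_2$ be the sums of the constituents of $\psi$ whose Arthur $\SL_2$-factors have odd and even dimension respectively. This is the decomposition given by the involution $\psi(1,1,-1)$. If $E=F$, all multiplicities in one of the partitions $\up(\psi_i)$ are even. So $\qr(\psi_1)+\qr(\psi_2)=\qr(\psi)$ in every case, by Lemma \ref{lem order}(c). Hence the component of $\xi_{\Theta(\psi_1,\psi_2)}$ in $\CE_{\qr(\psi)}$ is
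\[C\,\xi_{\psi_1,\qr(\psi_1)}\star_a\xi_{\psi_2,\qr(\psi_2)}\qquad\text{on }\CX(V).\]
Both factors are non-zero by Proposition \ref{prop stable}. On a Kostant section of $\g$ all the signs $\Delta_a$ equal $1$, so this component is non-zero by Lemma \ref{lem domain}. By (E), an orbit of profile $\qr(\psi)$ occurs in some $\pi\in\Pi_\psi$. Its partition is $d_{BV}(\up(\psi))$ by Lemma \ref{lem order}(b). With Part (i), this gives $\WFP(\pi)=\{d_{BV}(\up(\psi))\}$. \qed

\subsection{Proof of Theorem \ref{thm UB}}\label{sec proof UB}
If $\widehat{\pi}$ is tempered with parameter $\phi$, then $\widehat{\Pi}_\phi$ satisfies (E), and the proof of Part (i) above applies.

The general case follows by the reduction in \cite[Theorem 1.2]{HLLS24} and \cite{CK25}, which we recall for later use. Let $\sigma=\widehat{\pi}$ have parameter $\phi$ and standard module $\delta_1\times\dots\times\delta_r\rtimes\sigma_0$. Here the $\delta_i$ are essentially square-integrable, and $\sigma_0$ is tempered with parameter $\phi_0$. Then $\pi$ is a constituent of
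\[J(\sigma)=\widehat{\delta}_1\times\dots\times\widehat{\delta}_r\rtimes\widehat{\sigma}_0.\]
The partition induced from the $\WFP(\widehat{\delta}_i)$ and $d_{BV}(\up(\phi_0))$ is $d_{BV}(\up(\phi))$, by \cite[Proposition A2(c)]{BV85}; see \cite[\S12]{HLLS24} for a detailed proof. Induction of partitions preserves the order. So the bound for $\widehat{\sigma}_0$, together with (W2) and (W1), gives the bound for $\pi$. \qed

\section{Duals of $L$-packets}\label{sec L-packets}

\subsection{Proof of Theorem \ref{thm L-packets}(a)}
The tempered case is contained in \S\ref{sec proof Jiang}. Suppose that $\up(\phi)$ is special, and use the notation of \S\ref{sec proof UB}. By the tempered case, we may choose $\sigma\in\Pi_\phi$ with $\WFP(\widehat{\sigma}_0)=\{d_{BV}(\up(\phi_0))\}$. By (W2), $d_{BV}(\up(\phi))$ occurs in $J(\sigma)$. So it occurs in $\widehat{\sigma}'$ for some constituent $\sigma'$ of the standard module of $\sigma$. Let $\phi'$ be the parameter of $\sigma'$. Theorem \ref{thm UB} gives $d_{BV}(\up(\phi))\leq d_{BV}(\up(\phi'))$, whence
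\begin{equation}\label{eq special}
\up(\phi')\leq d_{BV}^2(\up(\phi'))\leq d_{BV}^2(\up(\phi))=\up(\phi).
\end{equation}

Write $\phi=\bigoplus_i\rho_i|\cdot|^{x_i}\otimes S_{a_i}$, where the $\rho_i$ are bounded, the $x_i$ are real, and $S_a$ is the $a$-dimensional irreducible representation of $\SL_2$. The number
\[\sum_ia_ix_i^2\dim\rho_i+\sum_i\frac{a_i^3-a_i}{12}\dim\rho_i\]
depends only on the infinitesimal parameter, which is the same for $\phi$ and $\phi'$ (see \cite[\S5.3]{HLLS24}). If $\sigma'\neq\sigma$, the first sum is strictly smaller for $\phi'$ than for $\phi$ (\cite[XI.2.13]{BW80}). The second sum is not larger, by \eqref{eq special} and the convexity of $a^3-a$. This is a contradiction. So $\sigma'=\sigma$, and $\WFP(\widehat{\sigma})=\{d_{BV}(\up(\phi))\}$ by Theorem \ref{thm UB}. \qed

\subsection{Proof of Theorem \ref{thm L-packets}(b)}
Let $\chi$ run over the $m$ characters of $F^\times$ with $\chi^2=1$. Let $\delta_\chi$ be the twist of the Steinberg representation of $\GL_2(F)$ by $\chi(\det)|\det|^{1/2}$. Put
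\[\phi=1\oplus\bigoplus_\chi\big(\chi|\cdot|^{1/2}\otimes S_2\oplus\chi|\cdot|^{-1/2}\otimes S_2\big).\]
The packet $\Pi_\phi$ has one member, the Langlands quotient $\sigma$ of $(\times_\chi\delta_\chi)\rtimes1$. We have $\up(\phi)=[2^{2m},1]$ and $d_{BV}(\up(\phi))=[2m,2m]$.

For $X$ of type $[2l,2l]$ in a symplectic Lie algebra with form $h$, the symmetric form $h(X^{2l-1}\cdot,\cdot)$ has rank two. Let $\chi_X$ be the discriminant character of this binary form. Let $\sigma_\chi$ be the Langlands quotient of $\delta_\chi\rtimes1$ on $\Sp_4(F)$.

\begin{lemma}\label{lem Sp4}
The orbits occurring in $\widehat{\sigma}_\chi$ have partitions $\leq[2,2]$. None of them contains an $X$ of type $[2,2]$ with $\chi_X=\chi$.
\end{lemma}
\begin{proof}
The representation $\widehat{\sigma}_\chi$ is a constituent of $J_\chi=\chi(\det)|\det|^{-1/2}\rtimes1$, which gives the first assertion. By (W1), it remains to show the following: if $B$ is a binary quadratic space with discriminant character $\chi$, then the $B$-twisted Jacquet module of $\widehat{\sigma}_\chi$ along the Siegel parabolic subgroup is zero.

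For $J_\chi$ this module has dimension one (\cite{Kar79}; see also \cite{KR92}). Let $R(B)$ be the space of $\mathrm{O}(B)$-coinvariants of the Weil representation of $\Sp_4(F)$ on $\CS(B^2)$. It embeds in $J_\chi$ (\cite{Ral84}), and its $B$-twisted Jacquet module is non-zero. By exactness, it suffices to show that $\widehat{\sigma}_\chi$ is not a constituent of $R(B)$.

Consider the action of a scalar $t\in\GL_2(F)$ on normalized Siegel Jacquet modules. For $\CS(B^2)$, the module consists of test functions on the pairs $x\in B^2$ with zero Gram matrix, and $t$ acts by $f(x)\mapsto|t|^{-1}f(tx)$. Such a pair is zero or spans an isotropic line, and on each isotropic line multiplication by $t$ agrees with an element of $\SO(B)$. So the only central exponent of $R(B)$ is $|t|^{-1}$. On the other hand, $\sigma_\chi$ embeds in $\delta_\chi^\vee\rtimes1$, so it has the central exponent $|t|^{-1}$. By \cite[Th\'eor\`eme 1.7]{Aub95}, $\widehat{\sigma}_\chi$ has the central exponent $|t|$.
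\end{proof}

Suppose that an orbit of type $[2m,2m]$ occurs in $\widehat{\sigma}$. Let $X$ lie in it, and put $\chi=\chi_X$. The $\delta_{\chi'}$ may be taken in any order, so $\sigma$ is a quotient of $(\times_{\chi'\neq\chi}\delta_{\chi'})\rtimes\sigma_\chi$. Hence $\widehat{\sigma}$ is a constituent of a representation induced from a character of $\GL_2(F)^{m-1}$ and $\widehat{\sigma}_\chi$. All orbits of this induced representation have partitions $\leq[2m,2m]$, so the orbit of $X$ occurs in it by (W1).

By (W2), there is an isotropic flag $0=V_0\subset\dots\subset V_{m-1}$ with $\dim V_i=2i$ and $XV_i\subset V_{i-1}$, such that the operator $X_0$ induced on $V_{m-1}^\perp/V_{m-1}$ lies in the closure of an orbit occurring in $\widehat{\sigma}_\chi$. The image of $X^{m-1}$ lies in $V_{m-1}^\perp$, and
\[h(X^{2m-1}u,u')=\pm h(X_0X^{m-1}u,X^{m-1}u').\]
The left side has rank two. So $X_0$ has type $[2,2]$, its orbit occurs in $\widehat{\sigma}_\chi$, and $\chi_{X_0}=\chi_X=\chi$. This contradicts Lemma \ref{lem Sp4}. \qed

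\end{document}
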